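\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\EZ}{\mathcal{EZ}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CG}{\mathcal{CG}}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\md}{mid}

\begin{document}
\title[A short construction of an $\EZ$-structure]
{A short construction of an $\EZ$-structure for the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Hamenst\"adt's theorem that the thick part of
Teichm\"uller space can be compactified to an $\EZ$-structure for the mapping
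class group, with a small boundary on which the action is minimal, strongly
proximal and topologically free. A boundary point is a sequence in an injective
metric space in which each term is the midpoint of its two neighbors. The
construction does not need this space to be locally compact, and it yields an
$\EZ$-structure for every infinite group acting properly and coboundedly on an
injective space.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected oriented surface of finite type and negative Euler
characteristic, other than the thrice punctured sphere. Its \emph{mapping class
group} $\Mod(S)$ acts properly on the \emph{Teichm\"uller space} $\T(S)$. (It
makes no difference below whether orientation reversing classes are allowed.) To
obtain a cocompact action one passes to the \emph{thick part} $\T_\epsilon(S)$,
which consists of the marked hyperbolic structures without closed geodesics
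shorter than $\epsilon$. We fix an $\epsilon>0$ for which the following result
of \cite{JW10} holds.

\begin{theorem}[Ji--Wolpert]\label{jw}
If $\epsilon$ is small enough, then $\T_\epsilon(S)$ is contractible and has a
$\Mod(S)$-invariant triangulation, and the action of $\Mod(S)$ on it is proper
and cocompact.
\end{theorem}

We are concerned with compactifications of this space which behave like the
Gromov compactification of a hyperbolic group. The next two definitions make
this precise. We use them in the form given in \cite{H25}; the second goes back
to \cite{B96,FL05}.

\begin{defi}[Small boundary]
A compact $\Gamma$-space $Z$ is a \emph{boundary} of the finitely generated
group $\Gamma$ if $\Gamma\cup Z$ has a compact topology, inducing the discrete
topology on $\Gamma$ and the given one on $Z$, for which left translations
extend continuously by the action on $Z$. It is \emph{small} if right
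translations extend continuously by the identity of $Z$.
\end{defi}

\begin{defi}[$\EZ$-structure]\label{ez}
Let $\overline X$ be a compact metrizable space of finite dimension, let
$Z\subset\overline X$ be closed and nowhere dense, and put
$X=\overline X\setminus Z$. The pair $(\overline X,Z)$ is an
\emph{$\EZ$-structure} for $\Gamma$ if
\begin{enumerate}
\item $X$ is contractible and locally contractible;
\item each neighborhood $U$ of a point of $Z$ contains a neighborhood $V$ of
that point for which the inclusion $V\cap X\to U\cap X$ is null-homotopic;
\item $\Gamma$ acts properly discontinuously and cocompactly on $X$;
\item given a compact set $Q\subset X$ and an open cover of $\overline X$, all
but finitely many translates of $Q$ lie in a member of the cover;
\item the action extends continuously to $\overline X$.
\end{enumerate}
\end{defi}

Recall that an action on a compact space is \emph{minimal} if all orbits are
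dense, \emph{strongly proximal} if the orbit closure of each Borel probability
measure contains a Dirac mass, and \emph{topologically free} if only the
identity fixes a nonempty open set pointwise.

The last notion requires a convention. Let $K(S)<\Mod(S)$ be the normal subgroup
fixing all isotopy classes of simple closed curves. It is trivial unless $S$ is
a four times punctured sphere, a once or twice punctured torus, or closed of
genus two. In these four cases it is a finite group generated by hyperelliptic
involutions, and it acts trivially on $\T(S)$ \cite{FM12}, hence on every
compactification of $\T_\epsilon(S)$. So for these surfaces topological freeness
can only refer to $\Mod(S)/K(S)$, and we understand it in this way. The purpose
of this article is to give a simple proof of the main theorem of \cite{H25}.

\begin{theorem}[Hamenst\"adt]\label{main}
The space $\T_\epsilon(S)$ has a compactification
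$\overline\T(S)=\T_\epsilon(S)\sqcup\mathcal X(S)$ such that
\begin{enumerate}
\item $\mathcal X(S)$ is a small boundary for $\Mod(S)$;
\item $\Mod(S)$ acts minimally, strongly proximally and topologically freely on
$\mathcal X(S)$;
\item $(\overline\T(S),\mathcal X(S))$ is an $\EZ$-structure for $\Mod(S)$.
\end{enumerate}
\end{theorem}

A metric space is \emph{injective} if closed balls $B(x_i,r_i)$ have a common
point whenever $d(x_i,x_j)\le r_i+r_j$ for all $i,j$. Haettel, Hoda and Petyt
\cite{HHP23} showed that hierarchically hyperbolic groups, and $\Mod(S)$ in
particular, act properly and coboundedly on injective spaces. Apart from
Theorem \ref{jw}, this is all we use for parts (1) and (3), so the proof also
gives the following.

\begin{coro}\label{general}
An infinite group which acts properly and coboundedly by isometries on an
injective metric space admits an $\EZ$-structure. This applies to all infinite
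hierarchically hyperbolic groups.
\end{coro}

There are two earlier constructions for $\Mod(S)$. Hamenst\"adt \cite{H25} builds
a boundary from weighted laminations and finds contractible neighborhoods by
induction over subsurfaces, using Teichm\"uller geodesics and Strebel
differentials. Durham, Minsky and Sisto \cite{DMS25} compactify Rips complexes
of colorable hierarchically hyperbolic groups. They use asymptotically
$\mathrm{CAT}(0)$ metrics, which come from a stability theorem for cubical models
whose proof occupies most of their article. They report that they first tried to
use the injective metrics of \cite{HHP23}, without success.

For \emph{proper} injective spaces, Corollary \ref{general} is due to Basso
\cite{Ba20}, who builds on Descombes and Lang \cite{DL15}; see also \cite{Da25}.
This is the work closest to ours in method. Basso obtains discretely consistent
geodesics from a fixed point argument and then passes to a limit, for which
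properness is used. The spaces of \cite{HHP23} are not known to be proper. Our
observation is that no limit is needed: discrete geodesics with steps of length
about one already define a boundary, and it is compact because the space is
complete and the action is proper and cobounded.

\subsection*{Description of the boundary}
An injective space $E$ has an equivariant midpoint map. Fix $o\in E$. A point of
$\mathcal X(S)$ is a sequence $o=\xi_0,\xi_1,\xi_2,\dots$ in $E$ with
\[d(\xi_0,\xi_1)=1,\qquad \xi_k=\md(\xi_{k-1},\xi_{k+1})\quad(k\ge1),\]
and the topology is that of termwise convergence. The distance between the
$k$-th terms of two such sequences is a convex function of $k$. Compactness,
smallness, finite dimension and condition (2) of Definition \ref{ez} all come
from this convexity. We do not claim that this boundary is homeomorphic to the
space of laminations in \cite{H25}, and we do not address the further results
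proved there about that space.

\subsection*{Overview of the article}
Section \ref{sec:inj} contains a short proof of the theorem of \cite{HHP23} for
$\Mod(S)$ from standard facts about subsurface projections, so Theorem
\ref{main} does not depend on \cite{HHP23} or on cubical models. The boundary is
defined in Section \ref{sec:rays} and attached to $\T_\epsilon(S)$ in Section
\ref{sec:small}. Section \ref{sec:nbhd} verifies the homotopy condition. In
Section \ref{sec:proof} we deduce the dynamical statements from the Morse
property of pseudo-Anosov elements and finish the proof.

\section{An injective space for $\Mod(S)$}\label{sec:inj}

An isometric action of $\Gamma$ on a metric space with basepoint $o$ is
\emph{proper} if $\{g\mid d(o,go)\le r\}$ is finite for all $r$, and
\emph{cobounded} if the translates of some ball cover the space. In this section
$\Gamma=\Mod(S)$, and we prove

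\begin{theo}[Haettel--Hoda--Petyt]\label{hhp}
$\Mod(S)$ acts properly and coboundedly by isometries on an injective metric
space.
\end{theo}

The proof combines a version of the coarse Helly property from \cite{HHP23} with
the idea, due to Petyt and Zalloum \cite{PZ24}, of measuring distance by chains
of partitions.

\subsection{Subsurface projections}
Fix a word metric on $\Gamma$ and a complete clean marking $\mu$ of $S$. A
constant is \emph{uniform} if it depends only on these data, and $a\approx b$
means that the distance from $a$ to $b$ is uniformly bounded. The letters $Y,W$
denote connected essential subsurfaces other than pairs of pants, including
annuli and $S$ itself. For $x\in\Gamma$ let $\pi_Y(x)$ be the subsurface
projection of $x\mu$ to the curve graph $(\CG(Y),d_Y)$. It is a nonempty set of
uniformly bounded diameter, and $\pi_{gY}(gx)=g\pi_Y(x)$. Pick a vertex
$x_Y\in\pi_Y(x)$. We use four published facts.

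\begin{enumerate}
\item[(P1)] The graphs $\CG(Y)$ are uniformly hyperbolic \cite{MM99,MM00}. Thus
three points have a coarsely unique \emph{center}, a vertex uniformly close to
all sides of a geodesic triangle which they span.
\item[(P2)] The number $\sup_Yd_Y(x_Y,y_Y)$ is bounded in terms of the word
distance between $x$ and $y$, and conversely \cite[Section 2 and Theorem
6.12]{MM00}.
\item[(P3)] Any $x,y,z\in\Gamma$ have a \emph{centroid} $c\in\Gamma$: for all
$Y$, the vertex $c_Y$ is uniformly close to a center of $x_Y,y_Y,z_Y$
\cite[Section 3]{BM11}.
\item[(P4)] Call a family of vertices $b_Y\in\CG(Y)$ \emph{$\kappa$-consistent}
if, with distances measured after projection,
\begin{align*}
\min\{d_W(b_W,\partial Y),\,d_Y(b_Y,\partial W)\}&\le\kappa
 &&\text{when $Y$ and $W$ overlap},\\
\min\{d_W(b_W,\partial Y),\,d_Y(b_Y,b_W)\}&\le\kappa
 &&\text{when $Y\subsetneq W$}.
\end{align*}
The families $(z_Y)$, $z\in\Gamma$, are uniformly consistent. Conversely, for a
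$\kappa$-consistent family there is $z\in\Gamma$ with $\sup_Yd_Y(z_Y,b_Y)$
bounded in terms of $\kappa$ \cite[Section 4]{BKMM12}.
\end{enumerate}

Each inequality in (P4) involves only two subsurfaces. It persists, with a
larger $\kappa$, if the two vertices are moved a bounded amount. For the second
inequality this is the bounded geodesic image theorem \cite[Theorem 3.1]{MM00}:
a geodesic in $\CG(W)$ which stays far from $\partial Y$ has uniformly bounded
projection to $Y$. Hence (P4) implies:
\begin{enumerate}
\item[(P4$'$)] If for each pair $Y,W$ some $z\in\Gamma$ satisfies
$z_Y\approx b_Y$ and $z_W\approx b_W$, then a single $z\in\Gamma$ satisfies
$z_Y\approx b_Y$ for all $Y$.
\end{enumerate}

We write $(a|b)_p=\frac12(d(p,a)+d(p,b)-d(a,b))$ for the Gromov product in any
metric space. For a constant $L$ and a set $A\subset\Gamma$, let $\Hull(A)$ be
the set of $z\in\Gamma$ such that, for every $Y$, the set $\pi_Y(z)$ comes
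within $L$ of a geodesic with both endpoints in $\pi_Y(A)$. This operation is
monotone and $\Gamma$-equivariant, and $A\subset\Hull(A)$.

\begin{lemma}\label{helly}
The following holds for all sufficiently large $L$. If $\mathcal A$ is a
nonempty family of pairwise intersecting subsets of $\Gamma$, all of which meet
one finite set, then $\bigcap_{A\in\mathcal A}\Hull(A)\neq\emptyset$.
\end{lemma}

\begin{proof}
Regard $1_Y$ as the root of $\CG(Y)$, and call the distance to it the
\emph{height}. For $A\in\mathcal A$ put
\[t_Y(A)=\min\{(a_Y|a'_Y)_{1_Y}\mid a,a'\in A\}\in\tfrac12\mathbb N,\]
and let $p_Y(A)$ be a center of $1_Y,a_Y,a'_Y$ for a minimizing pair $a,a'$.
Every $c\in A$ satisfies $(a_Y|c_Y)_{1_Y}\ge t_Y(A)$. So by hyperbolicity,
\begin{equation}\label{height}
\text{for $c\in A$, a geodesic from $1_Y$ to $c_Y$ is uniformly close to
$p_Y(A)$ at height $t_Y(A)$.}
\end{equation}
Since all members of $\mathcal A$ meet one finite set, $t_Y$ is bounded on
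$\mathcal A$. Let $A^Y\in\mathcal A$ maximize it, and put $b_Y=p_Y(A^Y)$. For
$A\in\mathcal A$ and $c\in A\cap A^Y$, applying \eqref{height} to both sets
shows that
\begin{equation}\label{between}
\text{$b_Y$ is uniformly close to a geodesic from $p_Y(A)$ to $c_Y$.}
\end{equation}
As $p_Y(A)$ is uniformly close to a geodesic from $a_Y$ to $a'_Y$, it follows
that $b_Y$ is uniformly close to a side of the triangle $a_Y,a'_Y,c_Y$, whose
vertices lie in $\pi_Y(A)$. It therefore suffices to find $z\in\Gamma$ with
$z_Y\approx b_Y$ for all $Y$. By (P4$'$) we need only treat two subsurfaces $Y,W$
at a time.

Write $x\wedge y$ for a centroid of $1,x,y$. Given $A\in\mathcal A$, with
minimizing pairs $a,a'$ for $Y$ and $e,e'$ for $W$, put
$q(A)=(a\wedge a')\wedge(e\wedge e')$. Then $(a\wedge a')_Y\approx p_Y(A)$, while
$(e\wedge e')_Y$ is uniformly close to a point of height at least $t_Y(A)$ on a
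geodesic from $1_Y$ to $e_Y$. Thus $q(A)_Y\approx p_Y(A)$ by \eqref{height}, and
symmetrically $q(A)_W\approx p_W(A)$. Now take $c\in A^Y\cap A^W$ and let $z$ be
a centroid of $q(A^Y),q(A^W),c$. Then $z_Y$ is uniformly close to a center of
$b_Y,p_Y(A^W),c_Y$, so $z_Y\approx b_Y$ by \eqref{between}. Symmetrically,
$z_W\approx b_W$.
\end{proof}

\subsection{A metric defined by chains}
Fix $L$ as in Lemma \ref{helly}, and so large that $\Hull(\{x\})$ contains the
neighbors of $x$ in the Cayley graph. This is possible by (P2). For subsets of
$\Gamma$ write
\[A\ll B\quad\text{if}\quad \Hull(A)\subset B\ \text{ and }\
\Hull(B^c)\subset A^c.\]
This relation implies $A\subset B$, is equivalent to $B^c\ll A^c$, and persists
if $A$ is made smaller. A \emph{chain of length $n$ from $x$ to $y$} is a
sequence $A_1\ll\dots\ll A_n$ with $x\in A_1$ and $y\notin A_n$. Let $d(x,y)$ be
the supremum of the lengths of such chains, with $d(x,x)=0$.

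\begin{lemma}\label{chain}
The function $d$ is a left invariant metric on $\Gamma$ with finite balls. If
points $x_i\in\Gamma$ and integers $r_i\ge0$ satisfy $d(x_i,x_j)\le r_i+r_j$ for
all $i,j$, then some $z\in\Gamma$ satisfies $d(x_i,z)\le r_i+1$ for all $i$.
\end{lemma}

\begin{proof}
Invariance is clear, taking complements gives symmetry, and the chain $\{x\}$
gives $d(x,y)\ge1$ for $x\ne y$. In a chain from $x$ to $y$, the members not
containing $z$ form a chain from $x$ to $z$, and the others form a chain from $z$
to $y$. This is the triangle inequality. Neighbors in the Cayley graph are at
distance one by the choice of $L$, so $d$ is finite.

Fix $x,y,Y$ and put $\tau(z)=(z_Y|y_Y)_{x_Y}$. Up to a uniform error, $\tau(z)$
is the position of the nearest point projection of $z_Y$ to a geodesic from
$x_Y$ to $y_Y$. By hyperbolicity there is a uniform $L'>0$ such that for each
$z\in\Hull(A)$ there are $a,a'\in A$ with
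$\tau(a)-L'\le\tau(z)\le\tau(a')+L'$. Hence the sets $\{\tau\le iL'\}$, for the
integers $i$ with $0\le iL'<d_Y(x_Y,y_Y)$, form a chain from $x$ to $y$. So
$d_Y(x_Y,y_Y)\le L'd(x,y)$ for all $Y$, and balls are finite by (P2).

As balls are finite, it suffices to prove the last assertion for finitely many
$x_i$. Let $\mathcal A$ consist of all sets $A$ for which there are an index $i$
and sets with $x_i\in A_0\ll\dots\ll A_{r_i}=A$. Suppose that such a set is
disjoint from a second one, given by $x_j\in B_0\ll\dots\ll B_{r_j}$. Then
$A_{r_i}\subset B_{r_j}^c$, so
\[A_0\ll\dots\ll A_{r_i}\ll B_{r_j-1}^c\ll\dots\ll B_0^c\]
is a chain of length $r_i+r_j+1$ from $x_i$ to $x_j$, which is impossible. Lemma
\ref{helly} now gives a point $z$ in the hull of every member of $\mathcal A$. If
$d(x_i,z)\ge r_i+2$, there is a chain $A_0\ll\dots\ll A_{r_i+1}$ from $x_i$ to
$z$. But then $A_{r_i}\in\mathcal A$ and $z\in\Hull(A_{r_i})\subset A_{r_i+1}$, a
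contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hhp}]
Let $E$ be Isbell's injective hull of $(\Gamma,d)$, see \cite[Section 3]{L13}.
It is an injective space containing $(\Gamma,d)$, the action of $\Gamma$ extends
to an isometric action on it, and
\[d(p,z)=\sup_{x\in\Gamma}\big(d(x,z)-d(x,p)\big)
\qquad(p\in E,\ z\in\Gamma).\]
Given $p\in E$, apply Lemma \ref{chain} to all points $x\in\Gamma$, with radii
$\lceil d(x,p)\rceil$. The resulting $z\in\Gamma$ has $d(p,z)\le2$. So the
action is cobounded. It is proper because balls in $(\Gamma,d)$ are finite.
\end{proof}

\section{A space of rays}\label{sec:rays}

In Sections \ref{sec:rays}--\ref{sec:nbhd}, $\Gamma$ is any infinite group acting
properly and coboundedly by isometries on an injective space $E$. Fix $o\in E$,
write $|x|=d(o,x)$, and choose $R$ so that the open balls $B(go,R)$,
$g\in\Gamma$, cover $E$. By properness, a bounded set meets only finitely many of
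these balls, and the cover has finite multiplicity. The present section defines
the boundary $Z$ and the action on it.

The space $E$ is complete. By \cite[Proposition 3.8]{L13} one can choose
constant speed geodesics $\sigma_{xy}:[0,1]\to E$ from $x$ to $y$, equivariantly
under all isometries, so that
\begin{equation}\label{conical}
d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)\,d(x,x')+t\,d(y,y').
\end{equation}
Put $\md(x,y)=\sigma_{xy}(1/2)$. A \emph{string} is a finite or infinite
sequence $x_0,x_1,\dots$ in $E$ with $x_i=\md(x_{i-1},x_{i+1})$ at all inner
indices. The next lemma is in the spirit of the fixed point arguments of
\cite{DL15,Ba20}.

\begin{lemma}\label{string}
For any two strings, $i\mapsto d(x_i,y_i)$ is convex. For $p,x\in E$ and $n\ge1$
there is a unique string $p=x_0,\dots,x_n=x$, and it satisfies
$d(x_i,x_j)=|i-j|\,d(p,x)/n$.
\end{lemma}

\begin{proof}
Convexity is \eqref{conical} with $t=1/2$. Let $n\ge2$, and give the set of all
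sequences $p=x_0,\dots,x_n=x$ the complete metric
$\max_{0<i<n}d(x_i,y_i)/\sin\frac{\pi i}n$. Consider the map which replaces each
inner term by the midpoint of its neighbors. By \eqref{conical} and the identity
\[\tfrac12\big(\sin\tfrac{\pi(i-1)}n+\sin\tfrac{\pi(i+1)}n\big)
=\cos\tfrac\pi n\,\sin\tfrac{\pi i}n,\]
it is Lipschitz with constant $\cos\frac\pi n<1$. So it has a unique fixed point.

All steps of a string have the same length $s$. Comparison with a constant
string shows that $d(x_0,x_i)$ is convex in $i$, whence $d(x_0,x_n)\ge ns$. The
triangle inequality now forces $d(x_i,x_j)=|i-j|s$.
\end{proof}

Let $[p,x]$ be the string from $p$ to $x$ with $n=\lceil d(p,x)\rceil$ steps.
Denote its $k$-th term by $[p,x]_k$, with $[p,x]_k=x$ for $k\ge n$, and put
$r_k(x)=[o,x]_k$. A \emph{ray} is an infinite string $\xi=(\xi_k)_{k\geq0}$ with
$\xi_0=o$ and steps of length one. Let
\[Z\subset E^{\mathbb N}\]
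be the space of rays, with the product topology. For $\xi\in Z$ we put
$[o,\xi]=\xi$, $r_k(\xi)=\xi_k$ and $|\xi|=\infty$. A string \emph{passes within
$C$} of a point if one of its terms is at distance at most $C$ from that point.

\begin{lemma}\label{est}
Let $p,q,x,y\in E$ and $z,z'\in E\cup Z$, and let $0\le k\le l$ be integers,
$l\geq1$.
\begin{enumerate}
\item $r_k(r_l z)=r_kz$.
\item $d([p,x]_k,[q,y]_k)\le2d(p,q)+2d(x,y)+1$.
\item If $|z|,|z'|\ge l$, then $d(r_kz,r_kz')\le\frac kl\,d(r_lz,r_lz')$.
\item If $[o,z]$ passes within $C$ of $x$ and $|x|\ge l+C$, then
$d(r_kz,r_kx)\le\frac kl(2C+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $[o,z]$ has more than $l$ steps. Their length then lies
in $(1-\frac1l,1]$, so $\lceil|r_lz|\rceil=l$. By uniqueness, $[o,r_lz]$ is an
initial part of $[o,z]$.

(2) Put $D=d(p,q)+d(x,y)$, and say that $[p,x]$ and $[q,y]$ have $n\le n'$
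steps. Then $n'-n\le D+1$. For $k\ge n$ the distance in question is at most
$d(x,y)+n'-n\le2D+1$. For $k=0$ it is at most $D$, and on $[0,n]$ it is convex.

(3) The function $k\mapsto d(r_kz,r_kz')$ is convex on $[0,l]$ and vanishes at
$0$.

(4) Let $d(r_iz,x)\le C$. Both $i$ and $|z|$ are at least $|r_iz|\ge l$. By (1)
and (2), $d(r_lz,r_lx)=d(r_l(r_iz),r_lx)\le2C+1$. Now apply (3).
\end{proof}

For $z^j\in E\cup Z$ and $\xi\in Z$, we write $z^j\to\xi$ if $r_kz^j\to\xi_k$ for
every $k$. This forces $|z^j|\to\infty$. For example, $\xi_j\to\xi$ by Lemma
\ref{est}(1).

\begin{proposition}\label{conv}
\begin{enumerate}
\item Every sequence $z^j\in E\cup Z$ with $|z^j|\to\infty$ has a subsequence
converging to a ray. In particular, $Z$ is compact.
\item Let $x^j\in E$ converge to $\xi\in Z$, and let $z^j\in E\cup Z$. If
$[o,z^j]$ passes within a fixed distance of $x^j$, for instance if $d(z^j,x^j)$
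is bounded, then $z^j\to\xi$.
\item There is an action of $\Gamma$ on the set $Z$ such that $x^j\to\xi$ implies
$gx^j\to g\xi$ for $x^j\in E$. It satisfies $d(r_k(g\xi),g(\xi_k))\le2|go|+1$ for
all $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For fixed $l$, the points $r_lz^j$ lie in finitely many of the balls
$B(go,R)$. Pass to a diagonal subsequence so that, for each $l$, they eventually
lie in a single one. By Lemma \ref{est}(3),
\[\limsup_{i,j\to\infty}d(r_kz^i,r_kz^j)\le2Rk/l\qquad\text{for all }l>k.\]
So $(r_kz^j)_j$ is a Cauchy sequence, with a limit $\xi_k$. Since $\md$ is
continuous and the step length of $[o,z^j]$ tends to one, $(\xi_k)$ is a ray.

(2) This is immediate from Lemma \ref{est}(4).

(3) Let $x^j\to\xi$. By Lemma \ref{est}(2), the point $r_k(gx^j)$ is within
$2|go|+1$ of $[go,gx^j]_k=g(r_kx^j)$. So every subsequential limit $\eta$ of
$(gx^j)$ satisfies $d(\eta_k,g(\xi_k))\le2|go|+1$ for all $k$. At most one ray
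$\eta$ does so, because rays at bounded distance coincide by Lemma \ref{est}(3).
By (1) this ray exists and $gx^j$ converges to it. Call it $g\xi$. Taking limits
in $g(g'x^j)=(gg')x^j$ shows that this defines an action.
\end{proof}

\section{A small boundary}\label{sec:small}

We now attach $Z$ to a simplicial complex $X$ on which $\Gamma$ acts
simplicially, properly and cocompactly. Such a complex is locally finite and
finite dimensional. Moving a boundary from one model space to another is a
familiar procedure, see \cite[Lemma 1.4]{B96}, and \cite{EW23,FO20} for
boundaries defined by combings. We give the details in this section and the
next.

Fix a compact set $Q_0$ whose translates cover $X$. For each $x\in X$ choose
$g\in\Gamma$ with $x\in gQ_0$ and put $f(x)=go$. As both actions are proper, the
(discontinuous) map $f:X\to E$ has the following properties.
\begin{enumerate}
\item[(F1)] $d(f(gx),gf(x))$ is bounded independently of $g$ and $x$.
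\item[(F2)] A subset of $X$ is relatively compact if and only if its image is
bounded.
\end{enumerate}
It follows that the images of simplices have bounded diameter and, by
coboundedness, that there is a map $f':E\to X$ for which $d(ff'(p),p)$ is
bounded. We extend $f$ to $\overline X=X\sqcup Z$ by the identity of $Z$.

\begin{proposition}\label{compactification}
There is a compact metrizable topology on $\overline X$, inducing the given
topologies on $X$ and $Z$, in which $X$ is open and dense and
\begin{equation}\label{criterion}
z^j\text{ converges to }\xi\in Z\text{ in }\overline X
\quad\Longleftrightarrow\quad f(z^j)\to\xi.
\end{equation}
The space $\overline X$ has finite dimension and satisfies conditions (4) and (5)
of Definition \ref{ez}.
\end{proposition}

\begin{proof}
\emph{The topology.} Embed $E$ isometrically in a Banach space $\mathbb B$. Let
$\rho_k:X\to\mathbb B$ be the continuous map which equals $r_kf$ on vertices and
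is affine on simplices. By Lemma \ref{est}(4), for fixed $k$ we have
$\|\rho_k(x)-r_kf(x)\|\to0$ as $x$ leaves all compact sets. Let $X\cup\{\infty\}$
be the one point compactification. We topologize $\overline X$ as a subspace of
the metrizable space $(X\cup\{\infty\})\times\mathbb B^{\mathbb N}$, by means of
\[x\mapsto\big(x,(\rho_k(x))_k\big),\qquad\xi\mapsto(\infty,\xi).\]
Then $X$ and $Z$ keep their topologies, $X$ is open, and \eqref{criterion} holds.
Compactness follows from (F2) and Proposition \ref{conv}(1). By Proposition
\ref{conv}(2), the points $f'(\xi_j)$ converge to $\xi$, so $X$ is dense.

\emph{The action.} If $x^j\in X$ converges to $\xi\in Z$, then $gx^j$ converges
to $g\xi$, by (F1) and Proposition \ref{conv}(2),(3). Since $X$ is open and dense
in the metrizable space $\overline X$, this implies that $g$ is continuous on
$\overline X$.

\emph{Translates of a compact set $Q\subset X$.} Any sequence of distinct
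elements $g_j\in\Gamma$ has a subsequence for which $g_jo$ converges to a ray
$\xi$. For any choice of $x^j\in g_jQ$, the distance $d(f(x^j),g_jo)$ is bounded,
so $x^j$ converges to $\xi$. Hence along this subsequence, $g_jQ$ eventually lies
in any given neighborhood of $\xi$. This gives condition (4).

\emph{The dimension.} We argue as in \cite{Mo16}. Let $N$ be the multiplicity of
the cover of $E$ by the balls $B(go,R)$. Their preimages under $r_l:Z\to E$ form
an open cover of $Z$ of multiplicity at most $N$. The metric
$\sum_k2^{-k}d(\xi_k,\eta_k)$ induces the topology of $Z$. By Lemma \ref{est}(3),
the members of the cover have diameter at most
\[\sum_{k\le l}2^{-k}\,\frac{2Rk}l+\sum_{k>l}2^{-k}\,2k,\]
which tends to zero as $l\to\infty$. As $Z$ is compact, $\dim Z<N$. Finally,
$\overline X$ is the union of $Z$ and countably many closed simplices, so
$\dim\overline X\le\max\{\dim X,\dim Z\}$ by the countable sum theorem.
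\end{proof}

\begin{corollary}\label{small}
$Z$ is a small boundary for $\Gamma$.
\end{corollary}

\begin{proof}
Proposition \ref{compactification}, applied to the zero dimensional complex
$X=\Gamma$ with $f(g)=go$, shows that $Z$ is a boundary. If $g_j$ converges to
$\xi\in Z$ and $g\in\Gamma$, then $d(g_jgo,g_jo)=|go|$, so $g_jg$ also converges
to $\xi$ by Proposition \ref{conv}(2).
\end{proof}

\section{Neighborhoods of boundary points}\label{sec:nbhd}

Assume now that $X$ is contractible. This section verifies the remaining
condition (2) of Definition \ref{ez}.

Call the diameter of $f(A)$ the \emph{size} of a set $A\subset X$. By (F1) and
(F2), all sets of size at most $a$ can be translated into one compact set, and
this set contracts inside a larger compact set. Therefore:
\begin{enumerate}
\item[(F3)] For each $a$ there is $b$ such that every subset of $X$ of size at
most $a$ contracts inside a set of size at most $b$.
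\end{enumerate}
This allows us to imitate the maps $r_k$ by a homotopy of $X$.

\begin{lemma}\label{homotopy}
There are a constant $C$ and a continuous map $h:X\times[0,\infty]\to X$ with
$h(x,\infty)=x$ and $d\big(fh(x,t),r_{\lfloor t\rfloor}f(x)\big)\le C$ for all
$x\in X$ and $t<\infty$.
\end{lemma}

\begin{proof}
Give $X\times[0,\infty)$ the product cell structure, with the integers as the
vertices of $[0,\infty)$. By Lemma \ref{est}(2), the map
$F(x,t)=r_{\lfloor t\rfloor}f(x)$ sends closed cells to sets of bounded diameter.
For each closed simplex $\Delta$ choose an integer $n_\Delta\ge\sup_\Delta|f|$,
and let $P$ be the subcomplex $\bigcup_\Delta\Delta\times[n_\Delta,\infty)$. On
$P$ we have $F(x,t)=f(x)$, and we put $h(x,t)=x$ there. At the vertices outside
$P$ put $h=f'F$.

Suppose that $h$ is defined on the union of $P$ and the $(i-1)$-skeleton, with
$d(fh,F)$ bounded. Then $h$ sends the boundaries of the remaining $i$-cells to
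sets of bounded size. By (F3) it extends over these cells with images of bounded
size, so $d(fh,F)$ stays bounded. After $\dim X+1$ steps, $h$ is defined on
$X\times[0,\infty)$. Since $X$ is locally finite, $P\cup(X\times\{\infty\})$ is a
neighborhood of $X\times\{\infty\}$, so $h(x,\infty)=x$ is a continuous
extension.
\end{proof}

\begin{theo}\label{ezthm}
If $X$ is contractible, then $(\overline X,Z)$ is an $\EZ$-structure for
$\Gamma$.
\end{theo}

\begin{proof}
By Proposition \ref{compactification}, only condition (2) needs proof. Let $U$
be a neighborhood of $\xi\in Z$. For $l\in\mathbb N$ and $a>0$ put
\[V(l,a)=\{z\in\overline X\mid d(r_lf(z),\xi_l)<a\}.\]
By \eqref{criterion}, every sequence converging to $\xi$ eventually lies in this
set, so it is a neighborhood of $\xi$. Moreover,
\begin{equation}\label{basis}
\text{for fixed $a$, we have $V(l,a)\subset U$ for all large $l$,}
\end{equation}
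because any sequence $z^l\in V(l,a)$ converges to $\xi$, by Proposition
\ref{conv}(2) with $x^l=\xi_l$.

Take $h$ and $C$ from Lemma \ref{homotopy}, and fix $k$ with
$V(k,2C+4)\subset U$. Let $V=V(l,1)$, where $l\ge k$ will be chosen below. By
Lemma \ref{est}(1),(2) we have $V\subset V(k,3)$ and
\[d\big(r_kfh(x,t),r_kf(x)\big)\le2C+1\qquad(x\in X,\ t\ge k).\]
Hence $h$ maps $(V\cap X)\times[l,\infty]$ into $U\cap X$.

This homotopes the inclusion of $V\cap X$ to the map $h(\cdot,l)$, whose image is
sent by $f$ into the ball of radius $C+1$ about $\xi_l$. By (F3) this image
contracts inside a set $A\subset X$ such that $f(A)$ lies within a distance $b$
of $\xi_l$, where $b$ does not depend on $l$. As $r_l(\xi_l)=\xi_l$, Lemma
\ref{est}(2) gives $A\subset V(l,2b+2)$. By \eqref{basis} we can choose $l$ so
that this set lies in $U$. Then $V\cap X\to U\cap X$ is null-homotopic.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

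Let $\Gamma=\Mod(S)$ and let $E$ be the space from Theorem \ref{hhp}. It remains
to study the action on $Z$. We follow the pattern known for rank one isometries
of $\mathrm{CAT}(0)$ spaces \cite{BB08,H09}.

Fix a pseudo-Anosov element $\varphi$ and put $a_n=\varphi^no$. The subgroup
$\langle\varphi\rangle$ is undistorted and has the \emph{Morse property}: two
quasi-geodesics in $\Gamma$ with the same endpoints in $\langle\varphi\rangle$
are at a Hausdorff distance bounded in terms of their constants (\cite{Be06}, see
also \cite{DT15}). Call a path in $E$ a \emph{$3$-quasi-geodesic} if each subpath
is at most three times as long as the distance between its endpoints. Since $E$
is geodesic, the orbit map $\Gamma\to E$ is a quasi-isometry. So there is a
number $M$ with the following property.
\begin{enumerate}
\item[(M)] For $i\le j$, each $3$-quasi-geodesic joining $a_i$ and $a_j$ is at
Hausdorff distance at most $M$ from $\{a_i,\dots,a_j\}$.
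\end{enumerate}

Given a geodesic segment $\beta$ and a point $p$, follow $\beta$ up to a point
$u\in\beta$ nearest to $p$, and continue along a geodesic to $p$. We call this
path a \emph{diversion} of $\beta$ to $p$. It is a $3$-quasi-geodesic, since for
$s$ on the first piece and $t$ on the second we have $d(t,u)\le d(s,t)$ and hence
$d(s,u)\le2d(s,t)$. Note also that any $x,y,p\in E$ have a \emph{tripod point}
$c$, which lies on some geodesic between any two of them and satisfies
$d(c,p)=(x|y)_p$. It is obtained by intersecting the three balls whose radii are
the Gromov products.

For $x\in E$ choose $\nu(x)\in\mathbb Z$ so that $a_{\nu(x)}$ is nearest to $x$
among the $a_n$, with $\nu(o)=0$. From now on $C=4M+2$. The following lemma is
essentially due to Sisto and Zalloum \cite[Section 3]{SZ22}, and the proof is a
variant of theirs.

\begin{lemma}\label{gate}
For $x\in E$ and $n\in\mathbb Z$, the strings $[x,a_n]$ and $[a_n,x]$ pass within
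$C$ of $a_i$ for every $i$ in the closed interval between $n$ and $\nu(x)$.
\end{lemma}

\begin{proof}
Put $w=a_n$ and $p=a_{\nu(x)}$. Each of the two strings is $1$-dense in some
geodesic $\gamma$ from $w$ to $x$. It suffices to show that
$d(p,\gamma)\le3M+1$, for then (M), applied to a diversion of $\gamma$ to $p$,
gives the lemma.

A tripod point $c$ of $x,w,p$ is within $M$ of some $a_i$, by (M). As $c$ lies on
a geodesic from $x$ to $p$, no $a_i$ is nearer to $c$ than $p$ is. Thus
$(x|w)_p=d(c,p)\le M$.

Let $\alpha$ be a geodesic from $w$ to $p$. If $d(x,\alpha)\le2M+1$, then
$d(x,p)\le3M+1$ by (M), and we are done. Otherwise there is $y\in\gamma$ with
$d(y,\alpha)=2M+1$. Let $u$ be a tripod point of $x,y,p$. Since
$d(w,x)=d(w,y)+d(y,x)$, we have
\[d(u,p)=(x|y)_p=(x|w)_p+(p|w)_y\le M+d(y,\alpha)=3M+1.\]
Following $\gamma$ from $w$ to $y$ and then a geodesic to $u$ gives a geodesic
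$\beta$. By (M), a diversion of $\beta$ to $p$ stays within $2M$ of $\alpha$, so
it leaves $\beta$ before $y$. Hence a point of $\beta$ nearest to $p$ lies on
$\gamma$, and $d(p,\gamma)\le d(p,u)\le3M+1$.
\end{proof}

\begin{proposition}\label{dynamics}
As $n\to\pm\infty$, the points $a_n$ converge to rays $\varphi^\pm$ which are
fixed by $\varphi$. Moreover:
\begin{enumerate}
\item $\varphi^{\pm n}\xi\to\varphi^\pm$ as $n\to\infty$, for every
$\xi\in Z\setminus\{\varphi^\mp\}$.
\item $\Gamma\varphi^+\cup\Gamma\varphi^-$ is dense in $Z$.
\item An element fixing $\varphi^+$ or $\varphi^-$ commutes with a positive power
of $\varphi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Some subsequence $a_{n_j}$ with $n_j\to\infty$ converges to a ray $\varphi^+$. By
Lemma \ref{gate}, $[o,a_n]$ passes within $C$ of $a_{n_j}$ whenever
$0\le n_j\le n$. So $a_n\to\varphi^+$ by Proposition \ref{conv}(2), and $\varphi$
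fixes $\varphi^+$ by Proposition \ref{conv}(3). Here and below, the statements
for $\varphi^-$ are symmetric. We shall use the following remark: if $x^j\to\xi$
and all $[o,x^j]$ pass within $C$ of a point $y$, then so does $\xi$. Indeed, for
large $j$ the term close to $y$ has index at most $|y|+C+1$.

(1) Let $\xi\ne\varphi^-$. The ray $\xi$ contains $[o,\xi_k]$, so it passes
within $C$ of $a_{\nu(\xi_k)}$ for all $k$. If the numbers $\nu(\xi_k)$ were
unbounded below, Proposition \ref{conv}(2) with the constant sequence $z^j=\xi$
would give $\xi=\varphi^-$. So they have a lower bound $i\in\mathbb Z$. For
$n\ge-i$, the string $[a_{-n},\xi_k]$ passes within $C$ of $a_i$. Apply
$\varphi^n$ and let $k\to\infty$. We find that the ray $\varphi^n\xi$ passes
within $C$ of $a_{n+i}$. Hence $\varphi^n\xi\to\varphi^+$ by Proposition
\ref{conv}(2).

(2) Let $g\in\Gamma$. If $\nu(g^{-1}o)\le0$, then $[g^{-1}o,a_n]$ passes within
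$C$ of $o$ for all $n\ge0$. Applying $g$ and letting $n\to\infty$, we see that
the ray $g\varphi^+$ passes within $C$ of $go$. If $\nu(g^{-1}o)\ge0$, the same
holds for $g\varphi^-$. Thus, given $\xi\in Z$, for each $j$ some ray in
$\Gamma\varphi^+\cup\Gamma\varphi^-$ passes within $C+R$ of $\xi_j$. These rays
converge to $\xi$.

(3) The ray $\varphi^+$ passes within $C$ of all $a_n$ with $n\ge0$. If $g$ fixes
it, then $g$ moves its terms by a bounded amount, by Proposition \ref{conv}(3).
So $d(ga_n,a_n)=|\varphi^{-n}g\varphi^no|$ is bounded for $n\ge0$. By properness,
two of the elements $\varphi^{-n}g\varphi^n$ coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{jw} we may take $X=\T_\epsilon(S)$. Put $\mathcal X(S)=Z$ and
$\overline\T(S)=\overline X$. Parts (1) and (3) are Corollary \ref{small} and
Theorem \ref{ezthm}.

For part (2), let $\lambda$ be the attracting projective measured lamination of
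$\varphi$. By Proposition \ref{dynamics}(3), the stabilizers of $\varphi^+$ and
$\varphi^-$ fix $\lambda$. Let $c$ be an essential simple closed curve, with Dehn
twist $T_c$. Since $c$ intersects $\lambda$, the projective laminations
$T_c^n\lambda$ converge to $c$; this follows from the intersection number
estimate \cite[Proposition 3.4]{FM12}, which extends to measured laminations by
continuity. In particular no nonzero power of $T_c$ fixes $\lambda$, so the
orbits of $\varphi^+$ and $\varphi^-$ are infinite.

\emph{Minimality.} By the last remark, a nonempty closed invariant subset of $Z$
contains a point other than $\varphi^\pm$. By Proposition \ref{dynamics}(1) it
contains $\varphi^+$ and $\varphi^-$, and by Proposition \ref{dynamics}(2) it
equals $Z$.

\emph{Strong proximality.} Let $\theta$ be a Borel probability measure on $Z$. By
Proposition \ref{dynamics}(1) and dominated convergence, $\varphi^n_*\theta$
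converges to a measure $\theta'$ supported in $\{\varphi^+,\varphi^-\}$. Choose
$g$ with $g^{-1}\varphi^-\notin\{\varphi^+,\varphi^-\}$. Then
$(\varphi^ng)_*\theta'$ converges to the Dirac mass at $\varphi^+$, which
therefore lies in the orbit closure of $\theta$.

\emph{Topological freeness.} Suppose that $g$ fixes a nonempty open set
$U\subset Z$ pointwise. By minimality we may assume, after conjugating $g$, that
$\varphi^+\in U$. Then $g$ commutes with some $\varphi^N$, $N>0$. Every
$\xi\ne\varphi^-$ is carried into $U$ by a power of $\varphi^N$, and so is fixed
by $g$. Being a bijection, $g$ fixes all of $Z$. Hence each conjugate
$T_c^{-n}gT_c^n$ fixes $\varphi^+$, and with it $\lambda$. So $g$ fixes the
laminations $T_c^n\lambda$ and their limit $c$. As $c$ was arbitrary,
$g\in K(S)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
In the setting of Section \ref{sec:rays}, let $X$ be the nerve of the open cover
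$(B(go,R))_{g\in\Gamma}$ of $E$. The action of $\Gamma$ on $X$ is proper and
cocompact. By \eqref{conical}, a ball containing $x$ and $y$ contains
$\sigma_{xy}$. So $E$ and all nonempty finite intersections of balls are
contractible, and $X$ is contractible by the nerve theorem. Now apply Theorem
\ref{ezthm}. Hierarchically hyperbolic groups satisfy the hypothesis by
\cite{HHP23}.
\end{proof}

\begin{thebibliography}{BKMM12}

\bibitem[BB08]{BB08} W.~Ballmann and S.~Buyalo, \emph{Periodic rank one geodesics
in Hadamard spaces}, Contemp. Math. 469 (2008), 19--27.

\bibitem[Ba20]{Ba20} G.~Basso, \emph{Extending and improving conical bicombings},
arXiv:2005.13941.

\bibitem[Be06]{Be06} J.~Behrstock, \emph{Asymptotic geometry of the mapping class
group and Teichm\"uller space}, Geom. Topol. 10 (2006), 1523--1578.

\bibitem[BKMM12]{BKMM12} J.~Behrstock, B.~Kleiner, Y.~Minsky and L.~Mosher,
\emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012),
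781--888.

\bibitem[BM11]{BM11} J.~Behrstock and Y.~Minsky, \emph{Centroids and the rapid
decay property in mapping class groups}, J. Lond. Math. Soc. 84 (2011), 765--784.

\bibitem[B96]{B96} M.~Bestvina, \emph{Local homology properties of boundaries of
groups}, Michigan Math. J. 43 (1996), 123--139.

\bibitem[Da25]{Da25} D.~Danielski, \emph{On boundaries of bicombable spaces},
arXiv:2503.06673.

\bibitem[DL15]{DL15} D.~Descombes and U.~Lang, \emph{Convex geodesic bicombings
and hyperbolicity}, Geom. Dedicata 177 (2015), 367--384.

\bibitem[DMS25]{DMS25} M.~G.~Durham, Y.~Minsky and A.~Sisto, \emph{Asymptotically
CAT(0) spaces, $\mathcal Z$-structures, and the Farrell--Jones Conjecture},
arXiv:2504.17048.

\bibitem[DT15]{DT15} M.~G.~Durham and S.~J.~Taylor, \emph{Convex cocompactness
and stability in mapping class groups}, Algebr. Geom. Topol. 15 (2015);
arXiv:1404.4803.

\bibitem[EW23]{EW23} A.~Engel and C.~Wulff, \emph{Coronas for properly combable
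spaces}, J. Topol. Anal. 15 (2023); arXiv:1711.06836.

\bibitem[FM12]{FM12} B.~Farb and D.~Margalit, \emph{A primer on mapping class
groups}, Princeton Univ. Press, 2012.

\bibitem[FL05]{FL05} F.~T.~Farrell and J.-F.~Lafont, \emph{EZ-structures and
topological applications}, Comment. Math. Helv. 80 (2005), 103--121.

\bibitem[FO20]{FO20} T.~Fukaya and S.~Oguni, \emph{A coarse Cartan--Hadamard
theorem with application to the coarse Baum--Connes conjecture}, J. Topol. Anal.
12 (2020); arXiv:1705.05588.

\bibitem[HHP23]{HHP23} T.~Haettel, N.~Hoda and H.~Petyt, \emph{Coarse
injectivity, hierarchical hyperbolicity and semihyperbolicity}, Geom. Topol. 27
(2023), 1587--1633.

\bibitem[H09]{H09} U.~Hamenst\"adt, \emph{Rank-one isometries of proper
CAT(0)-spaces}, Contemp. Math. 501 (2009), 43--59.

\bibitem[H25]{H25} U.~Hamenst\"adt, \emph{An $\EZ$-structure for the mapping class
group}, arXiv:2505.18808.

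\bibitem[JW10]{JW10} L.~Ji and S.~Wolpert, \emph{A cofinite universal space for
proper actions for mapping class groups}, Contemp. Math. 510 (2010), 151--163.

\bibitem[L13]{L13} U.~Lang, \emph{Injective hulls of certain discrete metric
spaces and groups}, J. Topol. Anal. 5 (2013), 297--331.

\bibitem[MM99]{MM99} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of
curves I: Hyperbolicity}, Invent. Math. 138 (1999), 103--149.

\bibitem[MM00]{MM00} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of
curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000), 902--974.

\bibitem[Mo16]{Mo16} M.~Moran, \emph{Finite-dimensionality of
$\mathcal Z$-boundaries}, Groups Geom. Dyn. 10 (2016), 819--824.

\bibitem[PZ24]{PZ24} H.~Petyt and A.~Zalloum, \emph{Constructing metric spaces
from systems of walls}, with an appendix with D.~Spriano, arXiv:2404.12057.

\bibitem[SZ22]{SZ22} A.~Sisto and A.~Zalloum, \emph{Morse subsets of injective
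spaces are strongly contracting}, arXiv:2208.13859.

\end{thebibliography}

\end{document}
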